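\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{res}{Result}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\A{\mathbb A}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\Qp{\overline{\mathbb Q}_p}
\def\g{\mathfrak g}\def\n{\mathfrak n}\def\a{\mathfrak a}
\def\F{\mathcal F}\def\M{\mathcal M}\def\D{\mathcal D}\def\Y{\mathcal Y}
\def\E{\mathcal E}\def\O{\mathcal O}\def\ep{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Hom}{Hom}

\title[A zero-one law for residual Eisenstein classes]
{A Zero-One Law for Residual Eisenstein Classes of Odd Orthogonal Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A cuspidal representation $\sigma\otimes\tau$ of $GL_k\times SO_{2l+1}$, with $\sigma$ orthogonal, yields residual Eisenstein classes at $s=\frac12$ only if $L(\frac12,\sigma\times\tau)\neq0$. We study how often this condition holds when $\tau$ runs through a $p$-power level tower on a definite orthogonal group of arbitrary rank. The tower splits into finitely many classes. On each of them the central value vanishes for almost all or for almost no $\tau$, with a power saving. The same classes serve for all $p$-ordinary $\sigma$ of even rank and suitably large weights. For $k=2$ we show that at least one class is of the non-vanishing kind once the tame level is small enough. Consequently, arbitrarily many central values of degree $4l$ are simultaneously non-zero for a fixed positive proportion of $\tau$.
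\end{abstract}
\maketitle

\section*{Introduction}

Gotsbacher and Grobner \cite{GG} determined which generic cuspidal representations $\sigma\otimes\tau$ of a maximal Levi subgroup $GL_k\times SO_{2l+1}$ of an odd orthogonal group can produce residual Eisenstein cohomology. At the point $s=\frac12$ their answer contains one condition which functoriality does not decide:
\begin{equation}\label{nv}
L(\tfrac12,\sigma\times\tau)\neq0 .
\end{equation}
The size of the residual cohomology therefore depends on how often \eqref{nv} holds. One expects it for almost all pairs of root number $+1$. Mollified moments give positive proportions in small rank, as in \cite{KMV}, but they do not show that the proportion converges.

Here we use the Eisenstein classes to obtain information on \eqref{nv}. Let $H=SO(V_0)$, where $V_0$ is a positive definite quadratic space over $\Q$ of dimension $2l+1\geq3$. Fix a prime $p$, an isomorphism $\C\cong\Qp$, a dominant weight $\mu=(\mu_1,\dots,\mu_l)$ of $H$ and a compact open subgroup $C\subset H(\A_f^p)$. Let $\F$ be the set of automorphic representations of $H(\A)$ of weight $\mu$ and tame level $C$. Nothing is assumed at $p$. At level $p^j$ we count a representation by its contribution to the dimension of the space of forms of that level.

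A unitary cuspidal representation $\sigma$ of $GL_k(\A)$, $k=2m$, will be called \emph{admissible} if
\begin{enumerate}
\item[(i)] $\sigma$ is orthogonal, i.e. $L^S(s,\sigma,\mathrm{Sym}^2)$ has a pole at $s=1$;
\item[(ii)] $\sigma_\infty$ has parameter $\bigoplus_{i=1}^m\Ind_{\C^\times}^{W_\R}(z/\bar z)^{a_i}$, with integers $a_i\geq a_{i+1}+2$ and $a_m\geq\mu_1+l+1$;
\item[(iii)] $\sigma_p$ is unramified and ordinary, i.e. its Satake parameters have $p$-adic valuations $\pm a_1,\dots,\pm a_m$.
\end{enumerate}
For the precise form of the following statements see Theorems \ref{main1} and \ref{main2} and Corollary \ref{simul}.

\begin{res}
There is a finite partition $\F=\F_1\sqcup\dots\sqcup\F_t$ into sets of positive rational density with the following properties.
\begin{enumerate}
\item For every even $k$, every admissible $\sigma$ on $GL_k$ and every $i$, the proportion of $\tau\in\F_i$ of level $p^j$ which satisfy \eqref{nv} is either $O(p^{-j})$ or $1-O(p^{-j})$.
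\item If $k=2$ and $C$ is small enough in terms of the conductor of $\sigma$, the second alternative holds for at least one $i$.
\item If $C$ is small enough, there are $\delta>0$ and distinct $\sigma_1,\sigma_2,\dots$ on $GL_2$ such that, for every $r$, the $\tau$ with $\prod_{i\leq r}L(\frac12,\sigma_i\times\tau)\neq0$ have density $\delta$.
\end{enumerate}
\end{res}

This falls short of the expectation recalled above. We do not prove that root numbers are the only cause of vanishing on a class. For $k>2$ we do not prove that a non-vanishing class exists.

Several ingredients go back to earlier work. Residual representations contribute to cohomology in their lowest degree by Rohlfs and Speh \cite{RS}; see \cite{Mun} for the upper degree. Clozel and Kret \cite{CK}, following Harder, used Eisenstein cohomology to transport \eqref{nv} along automorphisms of $\C$. We transport it along a $p$-adic tower. For this we combine Hida's ordinary projector \cite{Hida} with a theorem of Harris on Iwasawa modules, which Calegari and Emerton \cite{CE} applied to Betti numbers.

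Conditions (ii) and (iii) amount to a Panchishkin condition. Under such a condition Loeffler \cite{Loe} conjectures the existence of $p$-adic $L$-functions on whole deformation spaces; for $GL_2\times GL_2$ they are constructed in \cite{Loe,HL}. Part (1) is the kind of conclusion one would draw from such a function, but we do not need one.

Part (2) uses an analogue of Ikeda's construction of Miyawaki liftings. For Siegel modular forms the non-vanishing of these liftings is conjectured to be governed by a central value \cite{Ik,At}. The principle that a non-zero period forces a pole of an Eisenstein series is that of \cite{GJR}. Central values attached to a pair of definite groups $SO_{N+1}\times SO_N$, whose weights interlace, are studied by equidistribution in \cite{Eq}.

The paper is organized as follows.

Section 1 contains the Iwasawa theory and defines the partition.

Section 2 expresses \eqref{nv} by a restriction map in cohomology.

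Section 3 shows that the ordinary part of cohomology still detects this map.

Sections 4 and 5 prove the zero-one law and the non-vanishing theorem.

\subsection*{Notation and Conventions}
The valuation $v$ of $\Qp\cong\C$ satisfies $v(p)=1$. We write $\O$ for the ring of integers of a sufficiently large finite extension of $\Q_p$, and $\nu=|\det|$. Induction and Jacquet modules are normalized. The length of a Weyl group element $w$ is $|w|$.

Let $F_\mu\cong F_\mu^*$ be the representation of $H$ of highest weight $\mu$, and put $(b_1,\dots,b_l)=\mu+\rho_H$. Fix a lattice $\mathcal L_0\subset V_0\otimes\Q_p$ and let $K_j\subset H(\Q_p)$ be its principal congruence subgroup of level $p^j$. Fix $j_0$ so large that $K=K_{j_0}$ is a uniform pro-$p$ group. Always $j\geq j_0$, and $\kappa_j=[K:K_j]$.

Let $\M=\bigoplus_\tau\tau_f^{\oplus m(\tau)}$ be the space of smooth, $H(\Q)$-equivariant functions $H(\A_f)\to F_\mu^*$, and put $\M_j=\M^{CK_j}$. For $S\subset\F$ let $\M_j(S)$ be the part of $\M_j$ belonging to $S$, and $\#_jS=\dim\M_j(S)$. The \emph{density} of $S$ is $\lim\#_jS/\#_j\F$. A sequence of numbers is \emph{negligible} if it is $O(p^{-j}\kappa_j)$. The same word is used for a sequence of vector spaces of negligible dimension, and for a set $S$ with $\#_jS$ negligible. Implied constants may depend on everything except $j$.

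We use the endoscopic classification \cite{Art,Ish,Shin,Tai}, and inherit its dependence on the twisted weighted fundamental lemma. Each $\tau\in\F$ has an Arthur parameter, which gives its Satake parameters outside a finite set of primes depending only on $H$, $C$ and $p$. We call $\tau$ \emph{tempered} if this parameter is a sum of cuspidal representations, necessarily symplectic. All local components of such a $\tau$, and of an admissible $\sigma$, are tempered by \cite{Ish,Car}, and $L(s,\sigma\times\tau)$ is entire. The remaining $\tau$ are negligible (Lemma \ref{temp}), so they may be ignored in all statements on $L$-values.

\section{Generalities on Iwasawa modules}

\subsection{}
The ring $\O[[K]]$ is a noetherian domain, so its modules have a rank. Put $\Lambda=\Qp\otimes_\O\O[[K]]$. By a \emph{$\Lambda$-module} we mean one obtained from a finitely generated $\O[[K]]$-module by extension of scalars. For such an $A$ let $A_j=H_0(K_j,A)$.

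\begin{lem}\label{harris}
Let $\phi:A\to B$ be a map of $\Lambda$-modules. The following are negligible:
$$\dim A_j-\kappa_j\rk A,\qquad H_i(K_j,A)\quad(i>0),\qquad \dim\ker\phi_j-\kappa_j\rk\ker\phi .$$
\end{lem}
\begin{proof}
The first assertion is Harris' theorem \cite[Thm. 2.1]{BLLS}. Apply it to an exact sequence $0\to A'\to\Lambda^r\to A\to0$ to get the second for $i=1$, and shift dimensions. For the third apply it to $A$, $B$ and $\mathrm{coker}\,\phi$.
\end{proof}

\subsection{Constructible sets}
The groups $H(\Q)\cap gCKg^{-1}$ are finite, hence trivial, because $K$ is torsion-free. Choosing representatives of $H(\Q)\backslash H(\A_f)/CK$, we identify $\M_j$ with the functions $K/K_j\to\Qp^{\,h}$, where $h=\dim\M_{j_0}$. Thus $\M_j^*=\D_j$ for the free module $\D=\Lambda^h$. Hecke operators away from $p$ are given by matrices over the group ring of $K$, so they act on $\D$. Put $\D_j(S)=\M_j(S)^*\subset\D_j$.

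For sequences of subspaces write $A_j\sim B_j$ if $(A_j+B_j)/(A_j\cap B_j)$ is negligible. This equivalence relation is compatible with intersections. Call $S\subset\F$ \emph{constructible} if there is a map of $\Lambda$-modules $\phi:\D\to B$ with $\ker\phi_j\sim\D_j(S)$.

\begin{prop}\label{atoms}
There are a partition $\F=\F_1\sqcup\dots\sqcup\F_t$ and positive integers $h_i$ with sum $h$ such that $\#_j\F_i-h_i\kappa_j$ is negligible and the following holds. For every constructible $S$ and every $i$, one of the sets $\F_i\cap S$ and $\F_i\setminus S$ is negligible.
\end{prop}
\begin{proof}
The set $\F$ is constructible. So is the intersection of two constructible sets, by the map $(\phi,\phi')$. Let $\mathcal B$ be the Boolean algebra generated by the constructible sets. The characteristic function of any $S\in\mathcal B$ is an integral combination of characteristic functions of constructible sets. By Lemma \ref{harris} there is an integer $h(S)\geq0$ with $\#_jS-h(S)\kappa_j$ negligible. This integer is additive, and $h(\F)=h$. Take a partition of $\F$ into the largest possible number of sets $\F_i\in\mathcal B$ with $h(\F_i)>0$.
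\end{proof}

\begin{lem}\label{temp}
The set of non-tempered $\tau\in\F$ is negligible.
\end{lem}
\begin{proof}
Fix a large prime $\ell$. Let $T$ be the spherical Hecke operator at $\ell$ with Satake transform $\prod_{i,i'}(\beta_i-\ell\beta_{i'})$, where $\beta_1,\dots,\beta_{2l}$ are the eigenvalues of the Satake parameter. It kills the non-tempered $\tau$ and has no zero on the tempered dual of $H(\Q_\ell)$.

For large $j$, only the identity of $H(\Q)$ contributes to the trace of a given Hecke operator at $\ell$ on $\M_j$. Hence the Satake parameters at $\ell$, which lie in a compact set, equidistribute for the Plancherel measure. Therefore $\dim\ker(T|\M_j)=o(\kappa_j)$. By Lemma \ref{harris} this kernel is negligible.
\end{proof}

\section{Residual Eisenstein classes}

\subsection{Kostant data}\label{kostant}
Let $\sigma$ be admissible. Let $X$ be a $\Q$-vector space with basis $x_1,\dots,x_k$, and put $G=SO(X\oplus V_0\oplus X^*)$. The stabilizer of $X$ is a maximal parabolic subgroup $P=LN$ with $L=GL(X)\times H$. Let $E$ be the representation of $G$ with highest weight $\lambda$, where
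$$\lambda+\rho=(a_1+\tfrac12,a_1-\tfrac12,\dots,a_m+\tfrac12,a_m-\tfrac12,b_1,\dots,b_l).$$
This weight is dominant by (ii). Define Kostant representatives $w^\pm$ by
$$w^\pm(\lambda+\rho)=(a_1\mp\tfrac12,\dots,a_m\mp\tfrac12,-a_m\mp\tfrac12,\dots,-a_1\mp\tfrac12,b_1,\dots,b_l).$$
They belong to the evaluation points $s=\pm\frac12$. Counting the roots of $\n$ which are negative on these vectors gives $|w^-|=2ml+m^2$ and $|w^+|=|w^-|+m$. The lowest degree of cuspidal cohomology of $GL_k$ is $m^2$. We put
$$q=|w^-|+m^2=k(l+m).$$

Let $K_\infty$ be a maximal compact subgroup of $G(\R)$ meeting $L(\R)$ in $O(k)\times H(\R)$. For a subgroup $B$ of $G$ put $S_B(U)=B(\Q)\backslash B(\A)/(K_\infty\cap B(\R))U$. Cohomology of $S_B$ means the limit over all $U$. We have $H^*(S_P,E)=H^*(S_L,H^*(\n,E))$, and the summand of $H^*(\n,E)$ attached to $w^-$ has the form $F'\otimes F_\mu$.

Put $\pi=\sigma\nu^{-1/2}\delta_P^{1/2}$. Then $\pi_f$ occurs once in $H^{m^2}_{cusp}(S_{GL(X)},F')$. Restriction to $S_P$, followed by projection to this summand, is a $P(\A_f)$-equivariant map
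$$\Res:H^q(S_G,E)\longrightarrow\pi_f\otimes\M .$$
On classes represented by automorphic forms it is computed by the constant term along $P$, see \cite[\S1]{Sch}.

\subsection{}
The following archimedean fact underlies \cite{RS}. We recall a proof. It applies to even orthogonal groups as well.

\begin{lem}\label{arch}
Let $I$ be a standard module of $G(\R)$, induced from a discrete series representation and an antidominant character, and let $J\subset I$ be its Langlands submodule. If $r$ is the lowest degree in which $H^*(\g,K_\infty;I\otimes E)\neq0$, then $H^r(\g,K_\infty;J\otimes E)\to H^r(\g,K_\infty;I\otimes E)$ is an isomorphism.
\end{lem}
\begin{proof}
Let $I_1$ be any such standard module with the infinitesimal character of $E^*$. Say it is induced from $M_1A_1N_1$, and let $w_1$ be the associated Kostant representative. Up to an additive constant, its length in the sense of \cite[Ch. 8]{Vog} is $d(I_1)=\frac12\dim A_1N_1-|w_1|$. Indeed, $\dim N_1-2|w_1|$ is the number of positive roots made negative by the Cartan involution.

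By \cite[III.3.3, II.5.4]{BW}, the cohomology of $I_1\otimes E$ either vanishes or begins in degree $\frac12\dim(G(\R)/K_\infty)-d(I_1)$. All composition factors of $I_1$ other than its Langlands submodule have smaller length \cite[\S8.6]{Vog}. By induction on the length, this submodule has no cohomology below that degree. Hence $I/J$ has none in degrees $\leq r$.
\end{proof}

For tempered $\tau$ put $I(s)=\Ind_{P(\A)}^{G(\A)}[\sigma\nu^s\otimes\tau]$, and let $J=\otimes J_v$ be the Langlands submodule of $I(-\frac12)$. Its finite part $J_f$ consists of functions $G(\A_f)\to\pi_f\otimes\tau_f$.

\begin{prop}\label{crit}
Let $\tau\in\F$ be tempered.
\begin{enumerate}
\item If $L(\frac12,\sigma\times\tau)=0$, the $\tau$-isotypic component of $\Res$ is zero.
\item If $L(\frac12,\sigma\times\tau)\neq0$, then for each embedding $\tau_f\subset\M$ the residues of Eisenstein series give a $G(\A_f)$-map $J_f\to H^q(S_G,E)$ whose composite with $\Res$ is $f\mapsto f(1)$.
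\end{enumerate}
\end{prop}
\begin{proof}
The long Weyl element can be chosen to centralize $H$, so each copy of $\tau$ may be treated separately. For a large finite set $S$ of places, the global intertwining operator on sections unramified outside $S$ is
$$\frac{L^S(s,\sigma\times\tau)\,L^S(2s,\sigma,\mathrm{Sym}^2)}{L^S(1+s,\sigma\times\tau)\,L^S(1+2s,\sigma,\mathrm{Sym}^2)}\ \bigotimes_{v\in S}M_v(s).$$
By temperedness, the local $L$-factors and the operators $M_v(s)$ are holomorphic at $\frac12$, and $M_v(\frac12)$ has image $J_v$. So the Eisenstein series have a pole at $\frac12$ exactly when \eqref{nv} holds. In that case the constant term identifies the space of residues with $J$. The cohomology of $I_\infty(-\frac12)\otimes E$ begins in degree $q$, and (2) follows from Lemma \ref{arch}.

For (1), decompose $H^q(S_G,E)$ along the cuspidal support \cite{Fr,FS}. Only the support $\sigma\nu^{1/2}\otimes\tau$ can contribute to the component in question. As there is no pole, the corresponding space of automorphic forms is a sum of copies of $I(\frac12)\otimes S(\a_P^*)$. Its cohomology begins in degree $|w^+|+m^2>q$, see \cite[pp. 256--257]{Fr}.
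\end{proof}

\section{Ordinary parts}

\subsection{Level structures}
Let $z=\mathrm{diag}(p1_m,p^{-1}1_m)\in GL(X)(\Q_p)$. Let $Q=MR$ be the stabilizer of the isotropic space $X'=\langle x_1,\dots,x_m,x_{m+1}^*,\dots,x_k^*\rangle$. Its Levi factor $M=GL(X')\times H$ is the centralizer of $z$, and $z$ contracts $R$. So $Q$ is a conjugate of $P$, and both contain $H$.

Use the lattice $\Z_p^k\oplus\mathcal L_0\oplus\Z_p^k$ and the three blocks defined by $z$. For $i\geq j$, let $U_{j,i}\subset G(\Q_p)$ be the group of integral matrices which are block upper triangular modulo $p^i$ and have middle block $\equiv1$ modulo $p^j$. It has the Iwahori factorization
$$U_{j,i}=\bar R_i\,M_0K_j\,R_0,\qquad M_0=GL(X')(\Z_p),$$
and $U_{j,i}/U_{i,i}=K_j/K_i$. Put $U_j=U_{j,j}$. For arbitrary $i,j\geq j_0$, let $U^P_{j,i}$ be the group of elements of $P(\Q_p)\cap U_{j_0,i}$ whose image under $P\to H$ lies in $K_j$. It has the analogous factorization, and equals $P(\Q_p)\cap U_{j,i}$ if $i\geq j$. Put
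$$u=p^{\lambda_1+\dots+\lambda_k}\sum_{r\in R_0/zR_0z^{-1}}rz ,$$
and define $u_P$ by the same formula with $R_0\cap P$ in place of $R_0$.

The monoid generated by $U_{j_0}$ and $p^{\lambda_1+\dots+\lambda_k}z$ acts boundedly on $E$, since $z^aU_{j_0}z^b\subset U_{j_0}z^{a+b}U_{j_0}$. So it preserves an $\O$-lattice $\E$. Fix a neat tame level $U^p$, which we omit from the notation. Then $u$ and $u_P$ act on the cohomology of $S_G(U_{j,i})$ and $S_P(U^P_{j,i})$ with coefficients $\E$, and by transposition on homology with coefficients $\E^*$. They commute with $K$ and with change of level. We write $e$ for the projector onto the part on which the operator has unit eigenvalues.

The operators $u$ and $u_P$ map cohomology of level $(j,i+1)$ to cohomology of level $(j,i)$, because $z^{-1}\bar R_iz\subset\bar R_{i+1}$. As in \cite{Hida} it follows that
\begin{equation}\label{indep}
\text{the ordinary integral (co)homology of level $(j,i)$ does not depend on $i$.}
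\end{equation}

\begin{lem}\label{control}
The $\O[[K]]$-modules $\mathbb H_b=\varprojlim_j eH_b(S_G(U_j),\E^*)$ are finitely generated. For $\mathbb H=\Qp\otimes\mathbb H_q$, the map $H_0(K_j,\mathbb H)\to eH_q(S_G(U_j),E^*)$ has negligible kernel.
\end{lem}
\begin{proof}
Apply $e$ to the Hochschild--Serre spectral sequence of $S_G(U_i)\to S_G(U_{j,i})$. Use \eqref{indep} and take the limit over $i$, which is exact on compact modules. This gives
$$H_a(K_j,\mathbb H_b)\Longrightarrow eH_{a+b}(S_G(U_j),\E^*).$$
If $\mathbb H_{b'}$ is finitely generated for $b'<b$, it follows that $H_0(K,\mathbb H_b)$ is finite over $\O$. Then $\mathbb H_b$ is finitely generated by Nakayama's lemma. The kernel of the edge map is filtered by subquotients of terms with $a>0$, and Lemma \ref{harris} applies.
\end{proof}

\subsection{Slopes}
For an admissible representation of $G(\Q_p)$, the part of the $U_j$-invariants on which $u$ is invertible is isomorphic to the $M_0K_j$-invariants of the Jacquet module along $Q$ \cite[\S4.1]{Cas}. An eigenvalue $\omega$ of $z$ corresponds to an eigenvalue of $u$ of valuation
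\begin{equation}\label{slope}
v(\omega)+(\lambda+\rho)_1+\dots+(\lambda+\rho)_k .
\end{equation}
The analogous operators preserve the integral forms on a definite group. This yields the usual inequality. If $\Pi$ is automorphic on a definite group, of highest weight $\xi$, and $\eta$ is a dominant cocharacter over $\Q_p$, then every eigenvalue $\beta$ of $\eta(p)$ on the corresponding Jacquet module of $\Pi_p$ satisfies
\begin{equation}\label{newton}
v(\beta)\geq-\langle\xi+\rho,\eta\rangle .
\end{equation}

The next proposition is the main local step. It allows $\tau_p$ to be arbitrarily ramified.

\begin{prop}\label{local}
There is a line $\pi_p^{ord}\subset\pi_p$ with the following property. For all $j$ and all tempered $\tau\in\F$, evaluation at $1$ is an isomorphism
$$eJ_p^{U_j}\ \stackrel{\sim}{\longrightarrow}\ e(\pi_p\otimes\tau_p)^{U^P_{j,j}}=\pi_p^{ord}\otimes\tau_p^{K_j}.$$
\end{prop}
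\begin{proof}
Write the Satake parameters of $\sigma_p$ as $\alpha_i^{\pm1}$ with $v(\alpha_i)=-a_i$. Let $\chi_i$ be the unramified unitary character with $\chi_i(p)=\alpha_i$.

\emph{The target.} The operator $u_P$ acts only on the factor $\pi_p$. Up to a common constant, its non-zero eigenvalues are $\prod_{\alpha\in A}\alpha/\prod_{\alpha\notin A}\alpha$, where $A$ runs through the sets of $m$ Satake parameters. They are integral, because they occur in the cohomology of $S_P$. The least valuation is attained only once. Hence the target is $\pi_p^{ord}\otimes\tau_p^{K_j}$ with $\dim\pi_p^{ord}\leq1$, and $\pi_p^{ord}$ is independent of $j$ by \eqref{indep}.

\emph{The source.} The representation $J_p$ is a constituent of $\prod_i(\chi_i\nu^{1/2}\times\chi_i\nu^{-1/2})\rtimes\tau_p$. So it is a constituent of $\Theta\rtimes\tau_p$, where $\Theta=\prod_i\Theta_i$ and each $\Theta_i$ is $\chi_i\circ\det$ or $\chi_i\mathrm{St}$ on $GL_2$. If a Steinberg factor occurs, every constituent of $\Theta\rtimes\tau_p$ lies in a standard module whose exponent has at most $k-2$ entries $\frac12$ and all other entries $0$. This excludes $J_p$, whose exponent has $k$ entries $\frac12$ \cite[XI.2.13]{BW}.

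So $\Theta=\prod_i\chi_i\circ\det$, which is irreducible, unitary and unramified. Then $J_p$ is a direct summand of $\Theta\rtimes\tau_p$, and its Jacquet module along $Q$ surjects onto $\Theta\otimes\tau_p$. There $z$ acts by $\prod\alpha_i^2$, for which \eqref{slope} vanishes. Thus $\dim eJ_p^{U_j}\geq\dim\tau_p^{K_j}$.

It remains to show that evaluation at $1$ is injective on $eI_p(-\frac12)^{U_j}$ and intertwines $u$ with $u_P$.

\emph{Only the cell $PQ$ contributes.} Apply the geometric lemma \cite[\S6.3]{Cas}, \cite{Tad} to $I_p(-\frac12)$. The eigenvalues of $z$ on its Jacquet module are of the form
$$\omega=\beta\prod_{\alpha\in A}(\alpha p^{1/2})\prod_{\alpha\in A'}(\alpha p^{1/2})^{-1}.$$
Here $A$ and $A'$ are disjoint sets of Satake parameters, and the pair $(|A|,|A'|)$ labels the double coset in $P\backslash G/Q$. With $d=k-|A|-|A'|$, the number $\beta$ is an eigenvalue of $p1_d\in GL_d$ on a Jacquet module of $\tau_p$.

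By \eqref{newton}, $-v(\beta)\leq b_1+\dots+b_d$. So $-v(\omega)$ is at most a sum of $k$ distinct entries of $\pm(\lambda+\rho)$. For \eqref{slope} to vanish, these must be the $k$ largest entries. This forces $|A|=|A'|=m$, which is the cell $PQ$.

For any smooth $Q$-module, $u$ is locally nilpotent on the kernel of the map from $R_0$-invariants to the Jacquet module. Apply this to the steps of the Bruhat filtration. It follows that restriction to $PQ$ is injective on $eI_p(-\frac12)^{U_j}$, and that the restricted functions have compact support modulo $P$.

\emph{Support in the cell.} We have $PQ=PM_0R$, because $P\cap M$ is a parabolic subgroup of $M$ containing $H$. So there is a compact $\Omega\subset R$ such that all the restricted functions are supported in $PM_0\Omega$. The operator $u^a$ replaces this set by $PM_0z^a\Omega z^{-a}R_0$. Since $u$ is invertible on the ordinary part, the supports lie in $PM_0R_0$. Hence an ordinary $f$ is determined by $f(1)$.

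Finally, let $r\in R_0$ with $f(rz)\neq0$. Then $z^{-1}rz$ lies in $R\cap PM_0R_0=(R\cap P)R_0$, so $r\in(R_0\cap P)zR_0z^{-1}$. Therefore $(uf)(1)=u_P(f(1))$.
\end{proof}

\section{The zero-one law}

Let $Z(\sigma)$ be the set of tempered $\tau\in\F$ with $L(\frac12,\sigma\times\tau)=0$. Recall that the partition of Proposition \ref{atoms} was made without reference to $k$ or $\sigma$.

\begin{thm}\label{main1}
For every even $k$ and every admissible $\sigma$ on $GL_k$, the set $Z(\sigma)$ is constructible. Hence, for each $i$, either $\F_i\cap Z(\sigma)$ or $\F_i\setminus Z(\sigma)$ is negligible. In particular there is an integer $0\leq h(\sigma)\leq h$ with
$$\frac{\#_j\{\tau\in\F:\ L(\frac12,\sigma\times\tau)\neq0\}}{\#_j\F}=\frac{h(\sigma)}{h}+O(p^{-j}),$$
and up to negligible sets there are at most $2^h$ different sets $Z(\sigma)$.
\end{thm}
\begin{proof}
Choose $U^p=\prod U_\ell$ as follows. At the primes where all data are unramified, $U_\ell$ is hyperspecial. At the finitely many others it has an Iwahori factorization with respect to $P$. We take it so small that $U^p\cap L(\A_f^p)=C'\times C''$ with $(\pi_f^p)^{C'}\neq0$ and $C''\subset C$. By Jacquet's lemma \cite[Thm. 3.3.3]{Cas}, evaluation at $1$ is a surjection
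\begin{equation}\label{tame}
(J_f^p)^{U^p}\longrightarrow(\pi_f^p)^{C'}\otimes(\tau_f^p)^{C''}
\end{equation}
for every tempered $\tau\in\F$.

Fix a non-zero linear form $\xi$ on $(\pi_f^p)^{C'}\otimes\pi_p^{ord}$. Define
$$\theta_j:eH^q(S_P(U^P_{j,j_0}),E)\longrightarrow\M_j$$
by projecting to $\pi_f\otimes\M$ as in \ref{kostant}, applying $\xi$, and averaging over $C$.

The covering $S_P(U^P_{j,j_0})\to S_P(U^P_{j_0,j_0})$ is pulled back from the covering of finite sets $S_H(C''K_j)\to S_H(C''K)$. So it is trivial, compatibly in $j$. Before the averaging, $\theta_j$ acts fibre by fibre over $S_H(C''K_j)$, and on every sheet it is the same map as for $j=j_0$. The transposes of the $\theta_j$ therefore have bounded denominators, and they define a $\Lambda$-linear map
$$\D\longrightarrow\Qp\otimes\varprojlim eH_q(S_P(U^P_{j,j_0}),\E^*)\cong\Qp\otimes\varprojlim eH_q(S_P(U^P_{j,j}),\E^*).$$
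The isomorphism is \eqref{indep}. Push forward to $S_G(U_j)$ and apply $e$. We obtain a map of $\Lambda$-modules $\phi:\D\to\mathbb H$.

The composite of $\phi_j$ with $H_0(K_j,\mathbb H)\to eH_q(S_G(U_j),E^*)$ is the transpose of
$$\psi_j:eH^q(S_G(U_j),E)\longrightarrow eH^q(S_P(U^P_{j,j}),E)\stackrel{\theta_j}{\longrightarrow}\M_j .$$
By Lemma \ref{control}, $\ker\phi_j\sim(\mathrm{im}\,\psi_j)^\perp$.

By Proposition \ref{crit}(1), the image of $\psi_j$ lies in $\M_j(\F\setminus Z(\sigma))$. Let $\tau$ be tempered and not in $Z(\sigma)$. The map of Proposition \ref{crit}(2) is $G(\A_f)$-equivariant, so it commutes with $e$. Proposition \ref{local} and \eqref{tame} now show that the image of $\psi_j$ contains $\M_j(\{\tau\})$. By Lemma \ref{temp} we conclude that $\ker\phi_j\sim\D_j(Z(\sigma))$. The other assertions follow from Proposition \ref{atoms}.
\end{proof}

\section{Non-vanishing for $k=2$}

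\subsection{An auxiliary representation}
Let $\sigma$ be admissible on $GL_2$. Put $a=a_1$ and $c=a-l\geq\mu_1+1$. The central character $\eta$ of $\sigma$ belongs to an imaginary quadratic field $\Q(\sqrt{-D})$, in which $p$ splits by (iii). Let
$$W=V_0\perp DV_0,\qquad H'=SO(W)\supset H,$$
where $DV_0$ is $V_0$ with its form multiplied by $D$. The space $W$ underlies a Hermitian space of odd dimension over $\Q(\sqrt{-D})$. Hence $H'$ is compact at infinity, quasi-split at all primes and split at $p$.

The Arthur parameter $\sigma[2l+1]$ of $H'$ has the regular infinitesimal character $(a+l,\dots,a-l)$, and its component group is trivial. By Ta\"ibi's multiplicity formula \cite{Tai}, every member of its packet is automorphic, up to outer automorphisms at each place. Let $\Psi$ be such a representation. We may assume that it has vectors fixed by a tame level $U'$ which depends only on $V_0$ and the conductor of $\sigma$. Indeed, take the unramified member at the good primes. At each bad prime there are only finitely many local packets up to unramified twists of the inducing data.

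Let $\Y$ be one of the two families of maximal isotropic subspaces $y\subset W\otimes\Q_p$. Let $\Gamma_c$ be the space of polynomial functions of degree $c$ on the cone of vectors $\mathbf y\in\bigwedge^{2l+1}y$, $y\in\Y$. It is irreducible of highest weight $(c,\dots,c,\pm c)$, and we choose $\Y$ so that $\Psi_\infty\cong\Gamma_c$. Thus $\Psi_f$ consists of functions $H'(\A_f)\to\Gamma_c^*$.

Let $\Delta\in\Gamma_1$ be the pairing with a generator of $\bigwedge^{2l+1}V_0$. It is $H$-invariant. The open set $\Y^\circ=\{\Delta\neq0\}$ consists of graphs of anti-isometries $V_0\to DV_0$, so $H$ acts simply transitively on it. Since $\mu_1\leq c-1$, the Gelfand--Tsetlin rule shows that $F_\mu$ occurs in $\Gamma_{c-1}|_H$. Fix an $H$-embedding
$$\iota:F_\mu\longrightarrow\Delta\cdot\Gamma_{c-1}\subset\Gamma_c .$$
For $\varphi\in\Psi_f$ put $\varphi_H=\iota^*\circ\varphi|_{H(\A_f)}\in\M$.

\subsection{Restriction of residual classes}

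\begin{prop}\label{period}
If $\varphi_H$ has a non-zero component at a tempered $\tau\in\F$, then $L(\frac12,\sigma\times\tau)\neq0$.
\end{prop}
\begin{proof}
Let $G'=SO(X\oplus W\oplus X^*)\supset G$, and let $P'=L'N'$ be the stabilizer of $X$ in $G'$. The unramified part of the intertwining operator for $\sigma\nu^s\otimes\Psi$ is
$$\frac{L^S(s-l,\sigma\times\sigma)\,L^S(2s,\eta)}{L^S(s+l+1,\sigma\times\sigma)\,L^S(2s+1,\eta)} .$$
It has a pole at $s=l+1$, and local intertwining operators have no zeros. So the Eisenstein series have a pole there. The constant terms of their residues form a module $J'_\infty\otimes\mathcal R_f$ inside the representation induced from $\sigma\nu^{-l-1}\otimes\Psi$. Here $J'_\infty$ is the Langlands submodule and $\mathcal R_f\neq0$. Evaluation at $1$ maps $\mathcal R_f$ onto the irreducible inducing representation.

Let $e_1,e_2$ be the weights of $x_1,x_2$, and let $\ep_1,\dots,\ep_{2l+1}$ be the weights of a basis of some $y\in\Y$. Let $E'$ be the irreducible representation of $G'$ with extremal weight $(c-1)(e_1-e_2+\sum\ep_i)$. Consider the Kostant representative with inversion set $\{e_2-\ep_i\}$. Its summand in $H^{2l+1}(\n',E')$ has highest weight
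$$(c-1,\,-a-l\,;\ c,\dots,c).$$
So it is $F'\otimes\Gamma_c^*$, with the same $F'$ as in \ref{kostant}, and it belongs to $s=-l-1$. Here $q=2l+2$. By Lemma \ref{arch} there is a class $\Omega\in H^q(S_{G'},E')$ whose restriction to $S_{P'}$ is $\omega\otimes\varphi$, where $0\neq\omega\in\pi_f\subset H^1(S_{GL(X)},F')$.

We claim that $1\otimes\iota^*$ factors through the $L$-equivariant restriction map
\begin{equation}\label{nres}
F'\otimes\Gamma_c^*\subset H^{2l+1}(\n',E')\longrightarrow H^{2l+1}(\n,E').
\end{equation}
It suffices to check this on the highest weight line of $F'$. The space $\Gamma_c^*$ is spanned by the evaluations $\mathbf y^c$. Kostant's cocycle for $\mathbf y^c$ is the product of two factors. The first is the form on $x_2\wedge W\subset\n'$ given by pairing with $\mathbf y$. The second is the vector $\mathbf y^{c-1}\in\Gamma_{c-1}^*\subset E'$, whose $e_2$-weight is $1-c$.

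Restrict further to the abelian algebra $\a=x_2\wedge V_0\subset\n$, of dimension $2l+1$. We obtain the class of $\Delta(\mathbf y)\mathbf y^{c-1}$ in $H^{2l+1}(\a,E')=E'/\a E'$. Now $1-c$ is the lowest $e_2$-weight of $E'$, and $\a$ raises this weight. So $\Gamma_{c-1}^*$ injects into $E'/\a E'$. The map $\mathbf y^c\mapsto\Delta(\mathbf y)\mathbf y^{c-1}$ is the transpose of multiplication by $\Delta$, and $\iota^*$ factors through it. This proves the claim.

Extend the resulting map to an $L$-map $H^{2l+1}(\n,E')\to F'\otimes F_\mu$. By Kostant's theorem, $F'\otimes F_\mu$ occurs exactly once in $H^*(\n,E)$, and it occurs in the $\n$-cohomology of no other irreducible representation of $G$. So our $L$-map is induced by a $G$-map $E'\to E$. Restrict $\Omega$ to $S_G$ and apply this map. We get a class in $H^q(S_G,E)$ whose image under $\Res$ is $\omega\otimes\varphi_H$. Now use Proposition \ref{crit}(1).
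\end{proof}

\subsection{A $p$-adic measure}

\begin{prop}\label{many}
If $C$ is small enough in terms of $U'$, the forms $\varphi_H$ which lie in $\M_j$ span a space of dimension at least $\kappa_j-O(p^{-j}\kappa_j)$.
\end{prop}
\begin{proof}
Fix $y_0\in\Y(\Q_p)$, with stabilizer $B$, and an isotropic complement $y_1$. Let $z'$ act by $p^{-1}$ on $y_0$ and by $p$ on $y_1$. The packet of $\Psi_p$ is induced from the Siegel Levi subgroup. So $\Psi_p$ is a direct summand of the representation $\mathcal I$ induced from the character $g\mapsto\beta^{v(\det g|y_1)}$ of the Levi factor of $B$. Here $\beta$ is one of the two Satake parameters of $\sigma_p$.

Apply \eqref{newton} to $z'^{-1}$. It gives $-(2l+1)v(\beta)\geq-(2l+1)a+2c$. Since $c>0$, we must have $v(\beta)=-a$.

Regard $s\in\Gamma_c$ as the function $g\mapsto s(g^{-1}\mathbf y_0)$. Multiplication of functions embeds $\mathcal I\otimes\Gamma_c$ into the continuous functions on $H'(\Q_p)$ which transform on the left by a certain character of $B$. Its value at $z'$ is $(p^l\beta p^c)^{2l+1}$, a unit. So the character is unit-valued, and the supremum norm on $\mathcal I\otimes\Gamma_c$ is finite and $H'(\Q_p)$-invariant.

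Fix a non-zero vector in $(\Psi_f^p)^{U'}$. Together with the projection $\mathcal I\to\Psi_p$ it defines a map $f\mapsto\varphi_f$ from $\mathcal I$ to $\Psi_f$. Put
$$\Phi(f\otimes s)(g)=\langle\varphi_f(g),g_ps\rangle .$$
This is a non-zero $H'(\Q_p)$-map from $\mathcal I\otimes\Gamma_c$ to the continuous functions on the compact space $H'(\Q)\backslash H'(\A_f)/U'$.

The map $\Phi$ is bounded. To see this, let $f_0\in\mathcal I$ be the characteristic function of the unit ball in the big cell. Every orbit in $\Y(\Q_p)$ of a principal congruence subgroup of level $p^{2i}$ is a translate of this ball. So every element of $\mathcal I\otimes\Gamma_c$ is a sum of disjointly supported translates of elements of the finite-dimensional space $f_0\otimes\Gamma_c$. Translations are isometries on both sides, and the ultrametric inequality gives the bound.

Let $g_1,\dots,g_r\in H'(\A_f^p)$ represent $H'(\Q)\backslash H'(\A_f^p)/U'$, and assume $C\subset g_iU'g_i^{-1}$ for all $i$. For some $i$, the functional $\mathbf m=\Phi(\,\cdot\,)(g_i)$ is a non-zero bounded measure on $\Y(\Q_p)$. It is invariant under $H'(\Q)\cap g_iU'g_i^{-1}$, a Zariski dense lattice in $H'(\Q_p)$. Its support is therefore Zariski dense and meets $\Y^\circ$. Hence $\mathbf m$ is non-zero on some $K$-orbit $\mathcal K\subset\Y^\circ(\Q_p)$. This orbit is open and isomorphic to $K$, so the restriction of $\mathbf m$ is a non-zero element of $\Lambda$. Translating the tame vector, we may assume $g_i=1$.

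On functions supported on $\mathcal K$, the map $\Phi(\,\cdot\,)|_K$ is convolution by $\mathbf m$. Let $\mathcal C(K)$ be the space of continuous functions on $K$. The kernel of this convolution on $\Hom_{K_j}(F_\mu,\mathcal C(K))$ is dual to the $K_j$-coinvariants of $(\Lambda/\Lambda\mathbf m)\otimes F_\mu$. This module has rank $0$, so the kernel is negligible by Lemma \ref{harris}.

The $K_j$-invariant $f\in\mathcal I$ supported on $\mathcal K$ form a space of dimension $\kappa_j$. It embeds into $\Hom_{K_j}(F_\mu,\mathcal C(K))$ by $f\mapsto f\otimes\iota$. Hence $f\mapsto(\varphi_f)_H\in\M_j$ has negligible kernel on it.
\end{proof}

\subsection{}
We can now state the second main theorem.

\begin{thm}\label{main2}
For every integer $N$ prime to $p$ there is a compact open $C_N\subset H(\A_f^p)$ with the following property. If $C\subset C_N$ and $\sigma$ is an admissible representation of $GL_2(\A)$ of conductor dividing $N$, then $h(\sigma)\geq1$. Thus the $\tau\in\F$ with $L(\frac12,\sigma\times\tau)\neq0$ have positive density, and they include all but a negligible part of one of the classes $\F_i$. Each tempered $\tau$ among them gives non-zero residual Eisenstein classes in $H^{2l+2}(S_G,E)$.
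\end{thm}
\begin{proof}
Only finitely many fields $\Q(\sqrt{-D})$ occur, so $C_N$ can be chosen to satisfy the hypothesis of Proposition \ref{many} for all $\sigma$. By Proposition \ref{period}, the forms counted there lie in $\M_j(\F\setminus Z(\sigma))$. Now apply Lemma \ref{temp}, Theorem \ref{main1} and Proposition \ref{crit}(2).
\end{proof}

\begin{cor}\label{simul}
If $C$ is small enough, there are a rational number $\delta>0$ and distinct admissible representations $\sigma_1,\sigma_2,\dots$ of $GL_2(\A)$ such that, for every $r\geq1$,
$$\frac{\#_j\{\tau\in\F:\ L(\frac12,\sigma_i\times\tau)\neq0\text{ for }1\leq i\leq r\}}{\#_j\F}=\delta+O(p^{-j}).$$
\end{cor}
\begin{proof}
Fix an imaginary quadratic field in which $p$ splits. For every multiple $a$ of $6$ it has an unramified Hecke character, trivial on $\A^\times$, of infinity type $(z/\bar z)^a$. For large $a$ the induced representations of $GL_2(\A)$ are admissible, and they all have the same conductor. By Theorem \ref{main1}, infinitely many of them have the same set $Z(\sigma)$ up to negligible sets. By Theorem \ref{main2} its complement has positive density.
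\end{proof}

\subsection{A remark on the expected density}
Theorem \ref{main1} gives a gap principle. If \eqref{nv} holds for more than a negligible part of a class $\F_i$, then it holds for almost all of that class. The expected density-one statement for admissible $\sigma$ is thereby reduced to this much weaker bound, on each class on which the root number is not almost always $-1$. We do not know how to prove the bound on every such class.

\end{document}
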